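\documentclass[a4paper,10pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\ep{\varepsilon}
\def\cS{\mathcal{S}}
\def\cW{\mathcal{W}}
\def\cY{\mathcal{Y}}
\def\cG{\mathcal{G}}
\def\cM{\mathcal{M}}
\def\cK{\mathcal{K}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}

\title{Vortex shedding behind an airfoil in a 2D ideal fluid:\\ global existence and convergence to the Kutta-Joukowski flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

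\begin{abstract}
We consider the 2D Euler equations around an airfoil with a cusped trailing edge. Vorticity is released in a region of size $\ep$ behind the edge, at the rate dictated by the Kutta condition, and then moves freely. The incidence is raised from zero lift to any angle below $90^\circ$, at a rate at most $c|\log\ep|^{-4}$. We prove that the flow is global and converges to the Kutta-Joukowski flow, and we compute the $1/t$ correction to the circulation. We also derive Wagner's linear equation in the limit of small incidence. No stability of the wake is needed: the proof uses its sign and the fact that the stream carries it away at every scale.
\end{abstract}

\section{Introduction}

The lift of a wing in an ideal fluid is proportional to the circulation around it, which the steady equations leave undetermined. Kutta and Joukowski fixed its value by requiring the velocity to be bounded at the trailing edge. How a flow without circulation acquires this value was explained by Prandtl and quantified by Wagner \cite{Wag}: the edge sheds vorticity, the stream removes it, and Kelvin's theorem leaves the opposite circulation on the wing. Wagner's theory is linear, in that the wake is assumed to be flat and to travel with the undisturbed stream. It is the basis of unsteady aerodynamics \cite{KS,Sea,Cri} and is still being refined \cite{DB,LLW,TGM}. Free wakes, which roll up under their own velocity, have been studied by modelling and computation, see for instance \cite{KA,KP,Jon,BE}. On the mathematical side, Euler flows around obstacles with corners are constructed in \cite{GVL} and their uniqueness is studied in \cite{Lac}, but these flows shed nothing and their circulation is constant. Rolled-up solutions without an obstacle are built in \cite{Ell}. A selection of the unsteady Kutta amplitude by viscosity is obtained in \cite{YW} under structural hypotheses. To our knowledge, it has remained open, for any shedding model with a free wake, whether the wake does leave and the flow tends to that of Kutta and Joukowski.

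\bigskip

We answer this question for the model in which vorticity is released at a small distance $\ep$ from the edge, for slow manoeuvres of arbitrary amplitude. We identify $\R^2$ with $\C$. The fluid domain is $\Omega=Z(\{|\zeta|>1\})$, where $Z$ is holomorphic near $\{|\zeta|\ge1\}$ and injective on this set, $Z(\zeta)=\zeta+O(1)$ at infinity, and the only zero of $Z'$ in $\{|\zeta|\geq1\}$ is a simple zero at $\zeta=1$. Thus $\partial\Omega$ is smooth except for a cusp at the trailing edge $Z(1)$. Joukowski airfoils are of this form. In the frame of the airfoil, the velocity at infinity is
\[
A(t)=1+iV(t),\qquad V\in C^1(\R_+),\quad V(0)=0,\quad V'\ge0,\quad V\le V_{\max}.
\]
The angle $\alpha=\arctan V$ is the incidence, measured from the direction of zero lift. We set $\alpha_{\max}=\arctan V_{\max}$. The unknowns are the vorticity $\omega$, the velocity $u$ and the shedding rate $\gamma(t)$, which solve
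\begin{gather}
\partial_t\omega+u\cdot\nabla\omega=\gamma(t)\chi_\ep\ \text{ in }\Omega,\qquad \omega_{|t=0}=0,\label{E1}\\
\dive u=0,\quad \curl u=\omega,\quad u\cdot n_{|\partial\Omega}=0,\quad u=A(t)+O(|z|^{-2})\text{ at infinity},\label{E2}\\
u(t,\cdot)\text{ is bounded in }\Omega.\label{E3}
\end{gather}
The decay in \eqref{E2} expresses Kelvin's theorem: the circulation around the airfoil is $-\Gamma(t)$, where $\Gamma(t)=\int_0^t\gamma$. The Kutta condition \eqref{E3} determines $\gamma$. The source $\chi_\ep\in C_c^\infty(\Omega)$ is nonnegative, has integral $1$, and satisfies
\begin{equation}\label{source}
\|\chi_\ep\|_\infty\le\ep^{-3},\qquad \Supp\chi_\ep\subset Z\big(\{\sqrt\ep\le|\zeta-1|\le2\sqrt\ep,\ |\arg(\zeta-1)|\le\theta_0\}\big),
\end{equation}
with $\theta_0=(\pi/2-\alpha_{\max})/40$. Its support lies at a distance of order $\ep$ from the edge. We call \eqref{E1}-\eqref{E3} the \emph{shedding system}.

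\begin{rem}\label{rem:force}
Without a source the circulation is frozen and \eqref{E3} fails as soon as $V>0$. Releasing vorticity near the edge is the usual way to enforce the Kutta condition in computations \cite{KA,KP,BE}. Physically, $\ep$ stands for the size of the viscous region at the edge, which is a negative power of the Reynolds number \cite{Ste}. In terms of the velocity, \eqref{E1} reads
\[
\partial_tu+u\cdot\nabla u+\nabla p=\gamma(t) f_\ep,
\]
where $f_\ep$ is a smooth field supported within $O(\ep)$ of the edge, with $\curl f_\ep=\chi_\ep$ in $\Omega$. Such a field exists: subtract from $\chi_\ep$ a bump of integral $1$ placed inside the airfoil, and write the difference as a curl. Outside this small region, the unforced Euler equations hold.
\end{rem}

Let us first recall what the linear theory predicts. For the flat plate $Z=\zeta+1/\zeta$, it reduces \eqref{E3} to Wagner's equation
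\begin{equation}\label{plate}
\int_0^t\sqrt{\frac{t-\tau+4}{t-\tau}}\,d\Gamma(\tau)=4\pi V(t).
\end{equation}
If $V$ is eventually equal to $V_\infty$, then $\Gamma(t)\approx4\pi V_\infty(1-2/t)$ for large $t$. Two obstacles separate this picture from the nonlinear problem.
\begin{itemize}
\item The wake is a thin shear layer, and vortex sheets are violently unstable (see \cite{Wu}). A layer of thickness $\ep$ and strength $\delta$ has a growth rate of order $\delta/\ep$, so one cannot hope to compare its trajectories with those of a flat wake.
\item Solving \eqref{plate} for $\gamma$ costs one half of a time derivative, and this is applied to quantities that depend on the unstable wake. An irregular wake could thus make the edge shed concentrated vortices, strong enough to travel upstream and stay near the airfoil.
\end{itemize}

Our results can be summarized as follows; precise statements are given in Sections~\ref{sec:global} and~\ref{sec:long}.

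\begin{thm}
Let $V_{\max}$ be arbitrary, let $\ep$ be small, and assume that $V'\le c_0|\log\ep|^{-4}$, where $c_0>0$ depends only on the airfoil and on $V_{\max}$.
\begin{itemize}
\item The shedding system has a unique global classical solution. The shedding rate is nonnegative and the wake stays in a wedge behind the airfoil (Theorem~\ref{thm:global}).
\item The flow converges to the Kutta-Joukowski flow with incidence $\arctan V_\infty$, where $V_\infty=\lim V$. If $V$ is eventually constant, the force converges to the Kutta-Joukowski lift and
\[
\Gamma(t)=4\pi V_\infty\Big(1-\frac{2}{(1+V_\infty^2)\,t}+o\Big(\frac1t\Big)\Big)
\]
(Theorem~\ref{thm:KJ}).
\item When $\ep$ and the amplitude of $V$ tend to $0$, the rescaled circulation converges, uniformly in time, to the solution of Wagner's equation for the airfoil (Theorem~\ref{thm:wagner}).
\end{itemize}
\end{thm}

\begin{rem}
We do not treat shedding exactly at the edge ($\ep=0$), an impulsive start, or non-monotone manoeuvres. Each dyadic scale between $\ep$ and the chord contributes an error of the same size to our estimates, and we do not know whether the logarithm can be removed. The exponent $4$ is not optimized.
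\end{rem}

The proof only follows averages of the vorticity. Their evolution is controlled by symmetrizing the Biot-Savart kernel, as in the work of Delort \cite{Del} and Schochet \cite{Sch}. An explicit test function inverts the half derivative and rules out concentration at the edge. The support is confined by the method of Marchioro \cite{Mar} and Iftimie, Sideris and Gamblin \cite{ISG} (see \cite{ILN} for exterior domains), here in a scale-invariant region with a drift. These bounds are closed by a continuity argument, in which an exit property of the characteristics is propagated together with a Gronwall estimate on a finite time window. A scheme of this type was used by Glass, Han-Kwan and Moussa \cite{GHM} for the Vlasov-Navier-Stokes system.

\bigskip

Section~\ref{sec:cauchy} puts the system in conformal variables and solves it locally in time. Section~\ref{sec:wake} describes the region that will contain the wake and estimates the self-induced velocity there. Global existence is proved in Section~\ref{sec:global} and the asymptotic results in Section~\ref{sec:long}. The standard local theory is deferred to the Appendix.

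\section{The Cauchy problem for the shedding system}\label{sec:cauchy}

\begin{defi}
A \emph{solution} on $[0,T)$ consists of $\gamma\in C^0([0,T))$ and $\omega\in C^1([0,T)\times\Omega)$ satisfying \eqref{E1}-\eqref{E3}, such that $\Supp\omega(t)$ stays in a compact subset of $\Omega$ on each compact time interval.
\end{defi}

We work in the $\zeta$ plane and write
\[
s=\zeta-1=\rho e^{i\theta},\qquad Z'=a\,\frac s\zeta,\qquad m=|Z'|^{-2},\qquad h=1+2\Re\frac1s=\frac{|\zeta|^2-1}{|\zeta-1|^2}.
\]
On $\{|\zeta|\ge1\}$ the function $a$ is holomorphic, bounded and bounded away from zero, with $a=1+O(|\zeta|^{-1})$ and $a'=O(|\zeta|^{-2})$. A star marks quantities evaluated at a second point $\zeta_*$. Let $\mu_t$ and $\nu$ be the images under $Z^{-1}$ of $\omega(t)\,dx$ and $\chi_\ep\,dx$.

The only solution of \eqref{E2} that is square integrable near the edge is given by
\begin{equation}\label{BS}
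\bar u(Z(\zeta))\,Z'(\zeta)=\bar A-\frac A{\zeta^2}+\frac1{2\pi i}\int\Big(\frac1{\zeta-\zeta_*}-\frac1{\zeta-1/\bar\zeta_*}\Big)d\mu_t(\zeta_*).
\end{equation}
At $\zeta=1$ the right-hand side equals $-2iV+\frac i{2\pi}\int h\,d\mu_t$. Hence \eqref{E3} is equivalent to
\begin{equation}\label{kutta}
\int h\,d\mu_t=4\pi V(t).
\end{equation}
We build this constraint into the kernel. A direct computation gives
\begin{equation}\label{L}
\frac1{\zeta-\zeta_*}-\frac1{\zeta-1/\bar\zeta_*}+\frac{h_*}\zeta=\frac s\zeta L(\zeta,\zeta_*),\qquad
L:=\frac{\zeta_*}{s_*(\zeta-\zeta_*)}+\frac{\bar\zeta_*}{\bar s_*(\zeta\bar\zeta_*-1)}.
\end{equation}
Since $|\zeta\bar\zeta_*-1|\ge|\zeta-\zeta_*|$ when $|\zeta|,|\zeta_*|\ge1$, we have
\begin{equation}\label{Lbound}
|L(\zeta,\zeta_*)|\le\frac{2(1+1/\rho_*)}{|\zeta-\zeta_*|}.
\end{equation}
Under \eqref{kutta}, formula \eqref{BS} becomes
\begin{equation}\label{u}
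\bar u(Z(\zeta))=\frac{\bar As+2}{a\zeta}+\frac1{2\pi i\,a}\int L(\zeta,\zeta_*)\,d\mu_t(\zeta_*).
\end{equation}
The first term is the steady \emph{Kutta-Joukowski flow} with velocity $A$ at infinity; its circulation is $-4\pi V$. In the $\zeta$ plane, particles move with velocity $u/Z'=b+v$, where
\begin{equation}\label{bv}
b=\frac\zeta{\bar\zeta}\,\frac{A\bar s+2}{|a|^2s},\qquad v=\frac{i\,m}{2\pi}\int\overline{\frac s\zeta L(\zeta,\zeta_*)}\,d\mu_t(\zeta_*).
\end{equation}
Thus, for every $\varphi$ of class $C^1$ near the support of $\mu$ and $\nu$,
\begin{equation}\label{weak}
\frac d{dt}\int\varphi\,d\mu_t=\int\big(\partial_t\varphi+(b+v)\cdot\nabla\varphi\big)d\mu_t+\gamma\int\varphi\,d\nu.
\end{equation}
Taking $\varphi=h$, we see that \eqref{kutta} holds at all times if and only if
\begin{equation}\label{gamma}
\gamma\int h\,d\nu=4\pi V'-\int(b+v)\cdot\nabla h\,d\mu_t.
\end{equation}
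The shedding system is therefore equivalent to \eqref{bv}-\eqref{gamma} with $\mu_0=0$.

We call \emph{truncated system} the one in which the right-hand side of \eqref{gamma} is replaced by its positive part. Its solutions have $\mu_t\ge0$. We denote by $K_t$ the set of positions at time $t$ of the trajectories of $b+v$ that were in $\Supp\nu$ at some time in $[0,t]$. It contains $\Supp\mu_t$. The next result is proved in the Appendix.

\begin{prop}\label{prop:local}
The shedding system has at most one solution. The truncated system has a maximal solution on some interval $[0,T_{\max})$, on which $K_t$ is a compact subset of $\{|\zeta|>1\}$ depending continuously on $t$. If $T_{\max}<\infty$, then $\omega$ is unbounded or $K_t$ does not stay in a compact subset of $\{|\zeta|>1\}$.
\end{prop}

\section{The wake region}\label{sec:wake}

Unless otherwise stated, the constants $c,C$ and those implicit in $\lesssim$ and $\asymp$ depend only on the airfoil and on $V_{\max}$.

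\subsection{Definition and exit property}

Set $\ell=(\pi/2-\alpha_{\max})/20\le\pi/40$ and consider the convex sector
\[
\cS=\{\rho>0,\ -5\ell\le\theta\le\alpha_{\max}+9\ell\}.
\]
Both $|\theta|$ and $|\theta-\alpha|$ stay away from $\pi/2$ on $\cS$. Consequently, on $\cS$,
\begin{equation}\label{sizes}
|\zeta|\asymp|\bar As+2|\asymp1+\rho,\qquad|\zeta|-1\asymp\rho,\qquad h\asymp|b|\asymp1+\frac1\rho,\qquad m\asymp h^2,\qquad|\nabla m|\lesssim\frac m\rho.
\end{equation}
With $q=|a(1)|^2/4$, formula \eqref{bv} also gives, on $\cS$,
\begin{equation}\label{blim}
\Big|b-\frac1{2qs}\Big|\lesssim1,\qquad|b-A|\lesssim\frac1\rho.
\end{equation}
Let $\beta=\arg\zeta$, which lies between $0$ and $\theta$. The angle between the velocity $b$ and the radial direction is
\[
\Theta:=\arg\frac sb=2\theta-2\beta+\arg(\bar As+2).
\]
Now $\bar As+2=\bar A\zeta+A$ is the sum of two vectors with arguments $\beta-\alpha$ and $\alpha$, the first being the longer. Its argument therefore lies between $\beta-\alpha$ and $\beta/2$, whence
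\begin{equation}\label{Theta}
\min\Big(\theta-\alpha,\frac\theta2\Big)\le\Theta\le2\theta\quad\text{if }\theta\ge0,\qquad\qquad 2\theta-\alpha\le\Theta\le\frac\theta2\quad\text{if }\theta\le0.
\end{equation}

\begin{defi}
Let $g_1=\log(\sqrt\ep/\rho)$, $g_2=-\theta-\ell$ and $g_3=\Theta-\ell$. For $0\le j\le3$, the \emph{wake region} of index $j$ is
\[
\cW_j(t)=\{\zeta\in\cS:\ g_i(t,\zeta)\le j\ell\ \text{ for }i=1,2,3\}.
\]
\end{defi}

Since $\theta_0=\ell/2$, we have $\Supp\nu\subset\cW_0(t)$ for all $t$. By \eqref{Theta}, the points of $\cW_3(t)$ satisfy
\begin{equation}\label{W3}
\rho\ge\frac{\sqrt\ep}2,\qquad-4\ell\le\theta\le\alpha+8\ell,\qquad-\alpha-8\ell\le\Theta\le4\ell.
\end{equation}
In particular $\cW_3(t)$ lies in the interior of $\cS$. We also have $|\nabla g_i|+\rho|\nabla^2g_i|\lesssim1/\rho$ on $\cS$.

The field $b$ drives the wake region to infinity and enters it through its boundary, in the following quantitative sense.

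\begin{lem}\label{lem:geo}
There are $c,\rho_0>0$ such that, on $\cW_3(t)$:
\begin{itemize}
\item[(i)] $b\cdot\nabla h\le-c\,h/\rho^2$ and $b\cdot\nabla\Re(1/\zeta)\le-c\,h/|\zeta|^2$;
\item[(ii)] $(\partial_t+b\cdot\nabla)g_i\le-c\,h/\rho$ wherever $g_i\ge0$;
\item[(iii)] $|\theta|\le\pi/8$ wherever $\rho\le\rho_0$.
\end{itemize}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:geo}]
For $F$ holomorphic, $b\cdot\nabla\Re F=\Re(bF')$ and $b\cdot\nabla\Im F=\Im(bF')$.

(i) By \eqref{Theta} and \eqref{W3}, the angles $\arg(b/s^2)=-\Theta-\theta$ and $\arg(b/\zeta^2)=-\Theta+\theta-2\beta$ are at most $\alpha+12\ell\le\pi/2-8\ell$ in absolute value. We conclude with \eqref{sizes}.

(ii) We have $b\cdot\nabla g_1=-|b|\cos\Theta/\rho$ and $b\cdot\nabla g_2=|b|\sin\Theta/\rho$. Moreover $-\alpha-8\ell\le\Theta\le-\ell/2$ where $g_2\ge0$. This settles $i=1,2$.

Where $g_3\ge0$ we have $\ell\le\Theta\le4\ell$, hence $\theta>0$. Differentiating $\Theta=\Im\log\big(s^2(\bar As+2)/\zeta^2\big)$ gives
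\[
\partial_t\Theta=-V'\Re\frac1{\bar A+2/s}\le0,\qquad b\cdot\nabla\Theta=\frac{|b|}\rho\big(\cos\Theta\,\Im N-\sin\Theta\,\Re N\big),\qquad N=\frac2\zeta+\frac{\bar As}{\bar As+2}.
\]
The two terms of $N$ have arguments $-\beta$ and between $0$ and $\theta-\alpha$. Their real parts are thus at least $c/(1+\rho)$ and $c\rho/(1+\rho)$, so that $\Re N\gtrsim1$. It remains to check that
\[
\Im N=-\frac{2\rho\sin\theta}{|\zeta|^2}+\frac{2\rho|A|\sin(\theta-\alpha)}{|\bar As+2|^2}\le0.
\]
This is clear if $\theta\le\alpha$. If $\alpha\le\theta\le\alpha+8\ell$, then $|A|\sin(\theta-\alpha)=\sin\theta-V\cos\theta\le\sin\theta$, while $|\bar As+2|\ge|A|\rho+2\cos(\theta-\alpha)\ge\rho+1\ge|\zeta|$.

(iii) This follows from $\Theta=2\theta+O(\rho)$, $\Theta\le\pi/10$ and $\theta\ge-\pi/10$.
\end{proof}

\subsection{The self-induced velocity}

For $\zeta,\zeta_*\in\cS$ we write $\zeta\sim\zeta_*$ if $|\zeta-\zeta_*|\le c_1\min(\rho,\rho_*)$. The constant $c_1\in(0,1/2)$ is fixed so small that this implies $|g_i(\zeta)-g_i(\zeta_*)|\le\ell$ for each $i$. If $\zeta\not\sim\zeta_*$, then $|\zeta-\zeta_*|\gtrsim\rho+\rho_*$. The strength of a wake $\mu$ is measured by
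\[
\eta_\rho=\int\frac{h_*}{\rho+\rho_*}\,d\mu(\zeta_*)\le\eta:=\int\frac{h}{\rho}\,d\mu.
\]

\begin{lem}\label{lem:int}
Let $\mu\ge0$ have a bounded density and compact support in $\cS$, and let $v$ be given by \eqref{bv}.
\begin{itemize}
\item[(i)] For $\zeta\in\cS$,
\[
|v(\zeta)|\lesssim h\,\eta_\rho+h^2\int_{\zeta_*\sim\zeta}\frac{d\mu(\zeta_*)}{|\zeta-\zeta_*|}.
\]
\item[(ii)] Let $X$ be a vector field and $M$ a function on $\Supp\mu$ such that $|X|\le M$, and $|X-X_*|\le(M+M_*)|\zeta-\zeta_*|/\rho$ whenever $\zeta\sim\zeta_*$. Then
\[
\Big|\int X\cdot v\,d\mu\Big|\lesssim\int\eta_\rho\,h\,M\,d\mu.
\]
\end{itemize}
\end{lem}

For $X=\nabla\varphi$ one can take for $M(\zeta)$ a constant times the supremum of $|\nabla\varphi|+\rho|\nabla^2\varphi|$ on $B(\zeta,c_1\rho)\cap\cS$. The bound in (ii) is then that of the drift $\int|b|M\,d\mu$, multiplied by $\eta$. It does not involve the density of $\mu$.

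\begin{proof}[Proof of Lemma~\ref{lem:int}]
Write $v=v_1+v_2$, with
\[
v_1(\zeta)=\frac{i\,m}{2\pi}\int_{\zeta_*\sim\zeta}\frac{d\mu(\zeta_*)}{\bar\zeta-\bar\zeta_*}.
\]
If $\zeta_*\not\sim\zeta$, then \eqref{Lbound} and \eqref{sizes} give $m|sL/\zeta|\lesssim hh_*/(\rho+\rho_*)$. If $\zeta_*\sim\zeta$, the last two terms on the left of \eqref{L} are $O(1/\rho)$, because $|\zeta-1/\bar\zeta_*|\ge|\zeta|-1$ and $h_*/|\zeta|\asymp1/\rho$. After multiplication by $m$, they obey the same bound. Hence $|v_2|\lesssim h\eta_\rho$. This proves (i) and bounds the contribution of $v_2$ to (ii).

The kernel of $v_1/m$ is odd and the relation $\sim$ is symmetric, so
\[
\Big|\int X\cdot v_1\,d\mu\Big|\le\frac1{4\pi}\iint_{\zeta\sim\zeta_*}\frac{|mX-m_*X_*|}{|\zeta-\zeta_*|}\,d\mu\,d\mu_*\lesssim\int\frac{h^2M}\rho\,\mu(\{\zeta_*\sim\zeta\})\,d\mu(\zeta).
\]
Since $h\,\mu(\{\zeta_*\sim\zeta\})/\rho\lesssim\eta_\rho$, the proof is complete.
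\end{proof}

\section{Global existence and confinement of the wake}\label{sec:global}

\subsection{Statement of the result}

We set
\[
\Lambda=|\log\ep|,\qquad\delta=\sup V',\qquad V_\infty=\lim_{t\to\infty}V(t),\qquad\lambda=\delta+\sqrt{\delta V_\infty},
\]
and we discard the trivial case $\delta=0$. We shall use the quantities
\[
Y(t)=\int\frac{d\mu_t}\rho,\qquad E(t)=\int\frac{d\mu_t}{\rho(1+\rho)},\qquad\Phi(t)=\int(h-1)\,d\mu_t.
\]

\begin{thm}\label{thm:global}
There are $c_0,\ep_0>0$, depending only on the airfoil and on $V_{\max}$, with the following property. If $\ep\le\ep_0$ and $\delta\le c_0\Lambda^{-4}$, the shedding system has a unique solution on $\R_+$. For all $t\ge0$ it satisfies $\gamma(t)\ge0$, $\Supp\mu_t\subset\cW_2(t)$, and
\begin{equation}\label{main}
Y(t)\lesssim\lambda,\qquad\mu_t(\{\rho^2\le R\})\lesssim\lambda R\quad(0<R\le1),\qquad\eta(t)\lesssim\lambda\Lambda.
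\end{equation}
\end{thm}

Since $\rho^2$ is comparable to the physical distance to the edge, the second bound says that the wake is no more concentrated there than a vortex sheet of strength $\lambda$.

Consider the maximal solution of the truncated system. In the next three subsections we assume that $\Lambda\geq1$ and that, for some $T<T_{\max}$,
\begin{equation}\label{H}
K_t\subset\cW_3(t)\quad\text{and}\quad\eta(t)\le\frac\kappa\Lambda\qquad\text{for all }t\in[0,T].
\end{equation}
Here $\kappa\in(0,1]$ is a small constant. The implicit constants do not depend on $\kappa$ or $T$.

\subsection{The sign of the shedding rate}

\begin{lem}\label{lem:sign}
If $\kappa$ is small enough, the truncation is inactive on $[0,T]$, so that \eqref{kutta} holds. The function $\cY=\Phi+\int\Re(1/\zeta)\,d\mu_t$ satisfies
\begin{equation}\label{ric}
\cY\asymp\Phi\asymp Y,\qquad\cY'\le4\pi V'-cE,\qquad Y^2\lesssim V_\infty E.
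\end{equation}
In particular $Y\lesssim\lambda$ on $[0,T]$ and $\int_0^TE\lesssim1$. Moreover $\eta_\rho\lesssim1/(1+\rho)$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:sign}]
Lemma~\ref{lem:geo}(i) and Lemma~\ref{lem:int}(ii), with $M=C\rho^{-2}$, give
\[
\int(b+v)\cdot\nabla h\,d\mu_t\le-(c-C\kappa)\int\frac h{\rho^2}\,d\mu_t\le0.
\]
The right-hand side of \eqref{gamma} is thus nonnegative, and \eqref{kutta} follows. It reads
\begin{equation}\label{Phi}
\Phi=4\pi V-\Gamma.
\end{equation}
The same lemmas with $M=C|\zeta|^{-2}$, together with $\Re(1/\zeta)\le1$, show that the derivative of $\int\Re(1/\zeta)\,d\mu_t$ is at most $\gamma-cE$. Adding $\Phi'=4\pi V'-\gamma$ gives the differential inequality in \eqref{ric}. The equivalences are immediate. By the Cauchy-Schwarz inequality, $Y^2\le E\int(1+1/\rho)\,d\mu_t\lesssim V_\infty E$.

We obtain $\cY'\le4\pi\delta-c\cY^2/V_\infty$ with $\cY(0)=0$, whence $Y\lesssim\sqrt{\delta V_\infty}$. Integrating \eqref{ric} bounds $\int_0^TE$. Finally $\eta_\rho\le\min(\eta,4\pi V/\rho)$.
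\end{proof}

\subsection{No concentration at the edge}

\begin{lem}\label{lem:morrey}
The estimates \eqref{main} hold on $[0,T]$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:morrey}]
Fix $t_1\le T$. By \eqref{W3}, it is enough to consider $R\in[\ep/4,1]$. We work on the time window $[t_2,t_1]$, with $t_2=\max(0,t_1+R-1)$, and set $\sigma=R+t_1-t\in[R,1]$. Define
\[
F=\frac{q\,\sigma^{-1/2}s}{qs^2+\sigma},\qquad G=\frac{\sigma^{1/2}}{s(qs^2+\sigma)}=\frac{\sigma^{-1/2}}s-F.
\]
The quantity $qs^2+\sigma$ is conserved by the field $1/(2qs)$, which approximates $b$ near the edge. It follows that
\begin{equation}\label{key}
\Big(\partial_t+\frac1{2qs}\partial_s\Big)F=\frac{\sigma^{-3/2}}{2s}=\partial_t\Big(\frac{\sigma^{-1/2}}s\Big).
\end{equation}
On $\cS$ we have $\Re F\ge0$, $|qs^2+\sigma|\asymp\rho^2+\sigma$, and
\[
|\partial_sF|+\rho|\partial_s^2F|\lesssim M:=\frac{\sigma^{-1/2}}{\rho^2+\sigma}\asymp\frac{\rho|G|}\sigma.
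\]
Distinguishing between $\rho\le\sigma^{1/4}$ and $\rho\ge\sigma^{1/4}$, we also find $M\lesssim\sigma^{-3/4}(|G|+1/\rho)$.

Let $\cG=\int\Re G\,d\mu_t=\frac12\sigma^{-1/2}\Phi-\int\Re F\,d\mu_t$. When we differentiate, the terms containing $\sigma^{-3/2}\Phi$ cancel by \eqref{key}, and \eqref{weak} leaves
\[
\cG'=\frac12\sigma^{-1/2}\Phi'-\gamma\int\Re F\,d\nu-\int\Re\Big(\Big(b-\frac1{2qs}+v\Big)\partial_sF\Big)d\mu_t.
\]
We have $\Phi'\le4\pi\delta$ by \eqref{Phi}, and the second term is nonpositive. By \eqref{blim} and Lemma~\ref{lem:int}(ii), the third is at most $C\int(M+\eta M/\rho)\,d\mu_t$. Using $\delta+Y\lesssim\lambda$, we get
\begin{equation}\label{Gprime}
\cG'\le C\Big(\sigma^{-3/4}+\frac{\kappa}{\Lambda\sigma}\Big)\Big(\lambda+\int|G|\,d\mu_t\Big).
\end{equation}

On $\cW_3(t)\cap\{\rho\le\rho_0\}$, Lemma~\ref{lem:geo}(iii) gives $|\arg G|\le3\pi/8$, so $|G|\lesssim\Re G$. For $\rho\ge\rho_0$ we have $|G|\lesssim1/\rho$. Hence, for a large constant $C_1$,
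\[
\cM:=\cG+C_1\lambda\asymp\lambda+\int|G|\,d\mu_t.
\]
At time $t_2$, either $\mu_{t_2}=0$, or $\sigma=1$ and $|G|\lesssim1/\rho$. In both cases $\cM(t_2)\lesssim\lambda$. Gronwall's lemma and \eqref{Gprime} now yield
\[
\cM(t_1)\lesssim\lambda R^{-C/\Lambda}\lesssim\lambda,
\]
because $R\ge\ep/4$. At time $t_1$ we have $|G|\gtrsim1/R$ on $\{\rho^2\le R\}$, which proves the second estimate of \eqref{main}. For the third, note that $\eta\lesssim Y+\int_{\rho\le1}\rho^{-2}d\mu_t$, and sum over the $O(\Lambda)$ dyadic shells between $\rho=\sqrt\ep/2$ and $\rho=1$.
\end{proof}

\subsection{Confinement of the support}

\begin{lem}\label{lem:conf}
If $\kappa$ and $\ep_0$ are small enough, then $K_t\subset\cW_2(t)$ for all $t\in[0,T]$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:conf}]
Let $g$ be one of the functions $g_i$, let $n=\lceil10\Lambda\rceil$, and set $\varphi=g_+^n$. This function vanishes on $\Supp\nu$. Since $g_+\le1$ on $\Supp\mu_t$, Lemma~\ref{lem:int}(ii) applies to $X=\nabla\varphi$ with $M=Cn^2g_+^{n-2}/\rho$. Combining it with Lemma~\ref{lem:geo}(ii), we obtain
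\[
\frac d{dt}\int\varphi\,d\mu_t\le n\int\big(Cn\eta_\rho-c\,g_+\big)\,g_+^{n-2}\,\frac h\rho\,d\mu_t.
\]
We have $n\eta_\rho\le11\kappa$. For $\kappa$ small, the integrand is therefore nonpositive where $g\ge\ell/e$. Elsewhere we use $\eta_\rho\lesssim1/(1+\rho)$ and $h\lesssim\ep^{-1/2}$, which gives
\[
\frac d{dt}\int\varphi\,d\mu_t\le Cn^2(\ell/e)^{n-2}\,\ep^{-1/2}E.
\]
As $\int_0^TE\lesssim1$, it follows that
\[
\mu_t(\{g\ge\ell\})\lesssim n^2e^{-n}\ep^{-1/2}\lesssim\ep^9.
\]

Next, $\|\omega(t)\|_\infty\le\Gamma(t)\|\chi_\ep\|_\infty\lesssim\ep^{-3}$, and $Z'$ is bounded, so the density of $\mu_t$ is $O(\ep^{-3})$. Let $\zeta\in\cW_3(t)$ satisfy $g(\zeta)\ge2\ell$. Every $\zeta_*\sim\zeta$ satisfies $g(\zeta_*)\ge\ell$. Lemma~\ref{lem:int}(i) and Lemma~\ref{lem:interp} then give
\[
|v(\zeta)|\lesssim h\kappa+h^2(\ep^{-3}\ep^9)^{1/2}\lesssim h(\kappa+\ep^2).
\]
By Lemma~\ref{lem:geo}(ii), $(\partial_t+(b+v)\cdot\nabla)g<0$ at such points if $\kappa$ and $\ep_0$ are small. The trajectories that make up $K_t$ start from $\{g\le0\}$, so $g$ never exceeds $2\ell$ along them.
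\end{proof}

\subsection{Closing the estimates}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Fix $\kappa$ and $\ep_0$ as in Lemmas~\ref{lem:sign} and~\ref{lem:conf}. At $t=0$ we have $K_0\subset\cW_0(0)$ and $\eta=0$. Suppose that \eqref{H} holds on $[0,T]$. Then $K_t\subset\cW_2(t)$ by Lemma~\ref{lem:conf}. Since $\lambda\lesssim\sqrt\delta\le\sqrt{c_0}\,\Lambda^{-2}$, Lemma~\ref{lem:morrey} gives $\eta\le C\sqrt{c_0}/\Lambda\le\kappa/(2\Lambda)$ if $c_0$ is small. Both conditions of \eqref{H} are thus strictly improved. By continuity, \eqref{H} holds for every $T<T_{\max}$.

On $[0,T_{\max})$ the vorticity is $O(\ep^{-3})$ and its mass is at most $4\pi V_{\max}$. By Lemmas~\ref{lem:int}(i) and~\ref{lem:interp}, $b+v$ is bounded on $\cW_3(t)$ by a constant depending on $\ep$ but not on $t$. Hence $K_t$ stays in a compact subset of $\{|\zeta|>1\}$ on bounded time intervals, and $T_{\max}=\infty$ by Proposition~\ref{prop:local}. The truncation being inactive, we have solved the shedding system.
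\end{proof}

\section{Asymptotic behavior}\label{sec:long}

\subsection{Convergence to the Kutta-Joukowski flow}

Let $A_\infty=1+iV_\infty$, and let $u_\infty$ be the Kutta-Joukowski flow with velocity $A_\infty$ at infinity. The force on the airfoil is $\mathcal F(t)=-\oint_{\partial\Omega}p\,n$, where $p$ is the pressure of Remark~\ref{rem:force} and $n$ points into the fluid.

\begin{thm}\label{thm:KJ}
Consider the solution given by Theorem~\ref{thm:global}.
\begin{itemize}
\item[(i)] As $t\to\infty$, $\Gamma(t)$ increases to $4\pi V_\infty$, and $u(t)\to u_\infty$ uniformly on bounded subsets of $\Omega$.
\item[(ii)] Assume moreover that $V$ is constant on $[t_0,\infty)$. Then the image of $\omega(t)\,dx$ under $z\mapsto z/t$ converges narrowly to the Dirac mass of weight $4\pi V_\infty$ at $A_\infty$, and
\[
4\pi V_\infty-\Gamma(t)\sim\frac{8\pi V_\infty}{(1+V_\infty^2)\,t},\qquad\mathcal F(t)=4\pi i\,V_\infty A_\infty+O\Big(\frac1t\Big).
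\]
\end{itemize}
\end{thm}

The Dirac mass is the starting vortex, and $4\pi iV_\infty A_\infty$ is the Kutta-Joukowski lift.

\begin{proof}[Proof of Theorem~\ref{thm:KJ}]
In this proof the constants may depend on $\ep$ and $V$.

\medskip\noindent$\bullet$ \emph{Proof of (i).} By \eqref{ric}, $\cY-4\pi V$ is nonincreasing, so $\cY$ has a limit. This limit is $0$ because $\int_0^\infty Y^2\lesssim\int_0^\infty E<\infty$. The claim on $\Gamma$ follows from \eqref{Phi}. Now let $|\zeta|\le R$ in \eqref{u}, and use \eqref{Lbound}. The region $\rho_*\ge2R+2$ contributes $O(Y)$ to the integral. Its complement has mass $O(RY)$, so it contributes $O(\sqrt{RY})$ by Lemma~\ref{lem:interp}. Hence $u(t)\to u_\infty$ uniformly on bounded sets.

\medskip\noindent$\bullet$ \emph{The starting vortex.} From now on $V'=0$ for $t\ge t_0$. Then \eqref{ric} gives $\cY'\le-cE\le-c'\cY^2$, whence, for large $t$,
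\begin{equation}\label{decay}
Y(t)+\int_t^\infty E\lesssim\frac1t.
\end{equation}
Let $f\in C_c^\infty(\C)$ and apply \eqref{weak} on $[0,T]$ to $\varphi=f((\zeta-A_\infty t)/T)$, for which $|\nabla\varphi|+\rho|\nabla^2\varphi|\lesssim1/T$. We use \eqref{blim}, Lemma~\ref{lem:int}(ii) and $\eta_\rho h\lesssim1/\rho$ to get
\[
\int f\Big(\frac\zeta T-A_\infty\Big)d\mu_T=\int_0^T\gamma(t)\int f\Big(\frac{\zeta-A_\infty t}T\Big)d\nu\,dt+O\Big(\frac{t_0}T+\frac1T\int_0^TY\Big).
\]
The right-hand side tends to $4\pi V_\infty f(0)$ by dominated convergence. The total mass of $\mu_T$ tends to $4\pi V_\infty$, and $Z(\zeta)=\zeta+O(1)$. The narrow convergence follows.

\medskip\noindent$\bullet$ \emph{The circulation.} Let $d=8\pi V_\infty\Re(1/A_\infty)=8\pi V_\infty/(1+V_\infty^2)$. For $r\in(0,1/2)$, split $\Phi=2\int\Re(1/s)\,d\mu_t$ into the contributions $\Phi_1$ of $\{\rho>rt\}$ and $\Phi_2$ of $\{\rho\le rt\}$. The previous step shows that $t\Phi_1\to d$. On the other hand $0\le\Phi_2\le2(1+rt)E$, so that $\int_T^{2T}\Phi_2\lesssim r+1/T$ by \eqref{decay}. Letting $T\to\infty$ and then $r\to0$, we find
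\[
\int_T^{2T}\Big|\Phi(t)-\frac dt\Big|\,dt\longrightarrow0.
\]
For $t\ge t_0$ the function $\Phi=4\pi V_\infty-\Gamma$ is nonincreasing. Thus $\Phi(T)$ lies between its averages over $[T,(1+r)T]$ and over $[(1-r)T,T]$, and we conclude that $T\Phi(T)\to d$.

\medskip\noindent$\bullet$ \emph{The force.} For $|\zeta|=1$ and $\zeta_*\in\cW_2(t)$ we have $|\zeta-\zeta_*|\gtrsim\rho_*\gtrsim\sqrt\ep$. Hence $|L|\lesssim1/\rho_*$ and $|\nabla_{\zeta_*}L|\lesssim1/\rho_*$. Recall that $b+v$ is bounded on the wake. For $t\ge t_0$, \eqref{gamma} therefore gives $\gamma\lesssim Y$, and then \eqref{u} and \eqref{weak} give
\[
|u-u_\infty|+|\partial_tu|\lesssim Y\qquad\text{on }\partial\Omega.
\]
Along $\partial\Omega\setminus\{Z(1)\}$, the tangential derivative of $p+|u|^2/2$ is the tangential component of $\gamma f_\ep-\partial_tu$. So $p+|u_\infty|^2/2$ is constant on $\partial\Omega$ up to $O(Y)$, and $\mathcal F=\frac12\oint|u_\infty|^2n+O(1/t)$. By the Blasius formula, the main term equals $4\pi iV_\infty A_\infty$.
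\end{proof}

\subsection{Derivation of Wagner's equation}

Let $b^0$ be the field $b$ for $V=0$. It is tangent to the half-line $(1,\infty)$. The trajectory $\xi(t)>1$ that leaves the edge at time $0$, and the associated kernel, are given by
\[
\int_1^{\xi(t)}\frac{|Z'(x)|^2}{1-x^{-2}}\,dx=t,\qquad\cK(t)=h(\xi(t))=\frac{\xi(t)+1}{\xi(t)-1}.
\]
We have $\cK-1\asymp t^{-1/2}$ for $t\le1$ and $\cK-1\asymp t^{-1}$ for $t\ge1$.

\begin{thm}\label{thm:wagner}
Let $V_0\in C^1(\R_+)$ be bounded, with $V_0(0)=0$ and $0\le V_0'\le1$. Take $V_{\max}=1$, $\ep_j\to0$ and $0<\delta_j\le c_0|\log\ep_j|^{-4}$. For large $j$, let $\Gamma^j$ be the circulation shed by the solution with $\ep=\ep_j$ and $V=\delta_jV_0$. Then $\Gamma^j/\delta_j$ converges uniformly on $\R_+$ to the unique bounded, nondecreasing, Lipschitz function $\Gamma^0$ such that $\Gamma^0(0)=0$ and
\begin{equation}\label{wagner}
\int_0^t\cK(t-\tau)\,d\Gamma^0(\tau)=4\pi V_0(t).
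\end{equation}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:wagner}]
Here $\lambda\lesssim\delta_j$. By Theorem~\ref{thm:global}, the measures $\hat\mu^j=\mu^j/\delta_j$ have bounded mass and satisfy
\begin{equation}\label{mor0}
\hat\mu^j_t(\{\rho^2\le R\})\lesssim R\qquad(0<R\le1),
\end{equation}
while $\sup_t\eta^j\lesssim\delta_j|\log\ep_j|\to0$.

\medskip\noindent$\bullet$ \emph{Compactness.} Let $\varphi$ be smooth, zero near $\zeta=1$ and constant near infinity. By \eqref{weak} and Lemma~\ref{lem:int}(ii),
\[
\frac d{dt}\int\varphi\,d\hat\mu^j_t=\int b^0\cdot\nabla\varphi\,d\hat\mu^j_t+o(1),
\]
uniformly in $t$. Taking for $\varphi$ a cutoff at $\rho\asymp R$, with $R$ large, shows that the mass of $\{\rho\ge2R\}$ is at most $Ct/R+o(1)$. By Ascoli's theorem and \eqref{mor0}, along a subsequence, $\hat\mu^j_t$ converges narrowly for every $t$ to a measure $\mu^0_t$ on $\cS$. The limit satisfies \eqref{mor0}, vanishes at $t=0$, and is transported by $b^0$ away from $\zeta=1$. Estimate \eqref{mor0} also makes $h$ uniformly integrable, so that $\int h\,d\mu_t^0=4\pi V_0(t)$. Let $\Gamma^0(t)$ be the mass of $\mu^0_t$; it is the limit of $\Gamma^j(t)/\delta_j$.

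\medskip\noindent$\bullet$ \emph{Identification of the limit.} The stream function $\psi=\Im(\zeta+1/\zeta)$ satisfies $b^0\cdot\nabla\psi=0$, and $|\psi|\lesssim\rho^2$ near the edge. Test the limit equation with $\psi^2/(1+\psi^2)$, cut off at $\rho\asymp r$ and at $\rho\asymp R$. The cutoffs produce errors $O(t(r^2+1/R))$. Hence $\psi=0$ on the support of $\mu^0_t$, which means that $\mu_t^0$ is carried by $(1,\infty)$.

In the coordinate $y>0$ defined by $\zeta=\xi(y)$, the transport is a translation at unit speed. Thus $\mu^0_t(\{y>y_0\})=\Gamma^0(t-y_0)$, with $\Gamma^0=0$ for negative times. By \eqref{mor0}, $\Gamma^0$ is Lipschitz, and the constraint $\int h\,d\mu^0_t=4\pi V_0$ is exactly \eqref{wagner}.

\medskip\noindent$\bullet$ \emph{Conclusion.} The Laplace transform of $\cK$ is finite and positive on $(0,\infty)$, so \eqref{wagner} has only one solution in the stated class, and the whole sequence converges pointwise. Since $\Gamma^0$ is bounded, monotone and Lipschitz, the bounds on $\cK-1$ imply that $\int_0^t(\cK(t-\tau)-1)\,d\Gamma^0(\tau)\to0$. Hence $\Gamma^0(t)\to4\pi\sup V_0$. The functions $\Gamma^j/\delta_j$ are nondecreasing and bounded by this same value, and $\Gamma^0$ is continuous. The convergence is therefore uniform on $\R_+$.
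\end{proof}

\begin{rem}
The estimates on $\mu$ use the lower bound on $|a|$ only in $\cS$. The statements on $\Gamma$ thus remain true for the flat plate, for which $a=1+1/\zeta$, if the Kutta condition is understood as \eqref{kutta}. In that case $\cK(t)=\sqrt{(t+4)/t}$, and \eqref{wagner} is the classical equation \eqref{plate}.
\end{rem}

\section{Appendix}

\subsection{An interpolation inequality}

\begin{lem}\label{lem:interp}
If $0\le w\in L^1\cap L^\infty(\C)$, then $\displaystyle\int\frac{w(\zeta_*)}{|\zeta-\zeta_*|}\,d\zeta_*\le C\|w\|_1^{1/2}\|w\|_\infty^{1/2}$ for all $\zeta$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:interp}]
The integral is at most $2\pi r\|w\|_\infty+\|w\|_1/r$ for every $r>0$, and we optimize in $r$.
\end{proof}

\subsection{Local well-posedness}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $w=\omega\circ Z$, so that $\mu$ has density $w/m$. The field $(b+v)/m$ is divergence free, and the truncated system reads
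\[
\partial_tw+(b+v[w])\cdot\nabla w=\gamma[w]_+\,\chi_\ep\circ Z,
\]
where $\gamma[w]$ is given by \eqref{gamma}. Fix a compact set $K\subset\{|\zeta|>1\}$. If $w$ is supported in $K$, then by \eqref{L} the field $v[w]/m$ is, near $K$, the planar Biot-Savart field of $w/m$ plus an integral of $w$ against a smooth kernel. The classical potential estimates \cite[Chapters 3 and 4]{MB} give, near $K$ and with constants depending on $K$,
\[
\|v[w]\|_\infty\le C\|w\|_\infty,\qquad\|\nabla v[w]\|_\infty\le C(1+\|w\|_\infty)\log(e+\|\nabla w\|_\infty).
\]
Moreover $v$ is linear in $w$, and $|\gamma[w]-\gamma[\tilde w]|\le C(1+\|w\|_\infty+\|\tilde w\|_\infty)\|w-\tilde w\|_\infty$.

Start from a $C^1$ datum, and choose $K$ containing a neighborhood of its support, of $\Supp\nu$, and of the set $K_t$ at the starting time. Define $w^{n+1}$ by solving the linear transport equation with velocity $b+v[w^n]$ and source $\gamma[w^n]_+\,\chi_\ep\circ Z$. On a short time interval, the relevant trajectories stay in $K$ and the iterates are bounded in $C^1$. Their differences satisfy
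\[
\|(w^{n+1}-w^n)(t)\|_\infty\le C\int^t\|(w^n-w^{n-1})(\tau)\|_\infty\,d\tau,
\]
so they converge uniformly to a Lipschitz solution. Its velocity field is continuous in time with values in $C^1$, and integration along the characteristics shows that $w$ is $C^1$. The same estimate on differences proves uniqueness, with or without the positive part.

Finally, suppose that $w$ stays bounded and that $K_t$ stays in a compact subset of $\{|\zeta|>1\}$ up to a finite time. Then $\gamma$ is bounded, and the logarithmic estimate together with Gronwall's lemma bounds $\|\nabla w\|_\infty$. The construction can then be restarted with a uniform lifespan, which extends the solution.
\end{proof}

\end{document}
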